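\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf F}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Hodge theory for $p$-adic Grassmannians and valuated matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a non-Archimedean local field and let $s>0$. The smooth functions on all the Grassmannians of $\F^n$ form a graded algebra whose intersection numbers are averages of $|\det|^s$. We prove that this algebra satisfies Poincar\'e duality, the mixed hard Lefschetz theorem and the mixed Hodge--Riemann relations. For $s=1$ this proves conjectures of Alesker. We then remove the field: every valuated matroid with rational values defines a fan whose Chow ring has the same properties. Consequently, the hard Lefschetz theorem behind the Dowling--Wilson conjecture extends to these valuated matroids.
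\end{abstract}

\maketitle

\section{Introduction}

A recurring problem in representation theory is to decide which structures exist at every place of a number field. Here the problem is studied for the Grassmann representation. Let $\F$ be a local field, $K$ the maximal compact subgroup of $\GL_n(\F)$, and $X_k$ the Grassmannian of $k$-dimensional subspaces of $V=\F^n$. For $k\le n/2$, the $K$-finite functions on $X_k$ decompose without multiplicity into irreducibles $\U_\la$, where $\la$ runs over the partitions with at most $k$ parts. This is due to James and Constantine \cite{JC} for Archimedean fields and to Hill \cite{Hill} for the others. Onn \cite{Onn} asked how the $\U_\la$ at different places are related, and showed that their spherical functions are limits of a single family of $q$-polynomials.

At the real place these representations carry a further structure, which appears only when all $k$ are taken together. Those with $\la_2\le1$ make up the algebra of even valuations on convex bodies \cite{AB}. This algebra behaves like the cohomology of a projective manifold \cite{Kot,BKW}, and its Hodge--Riemann relations extend the Alexandrov--Fenchel inequality.

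\begin{question}
Does this Hodge theory exist at the non-Archimedean places?
\end{question}

We show that it does, that every $\U_\la$ takes part in it, and that it comes in a one-parameter family. From now on $\F$ is non-Archimedean and $s>0$ is fixed. To each decomposable vector $w\in\bigwedge^kV$ attach a symbol $x_w$, subject to
\[
x_{cw}=|c|^sx_w,\qquad x_wx_{w'}=x_{w\wedge w'},\qquad
\deg(x_{v_1}\cdots x_{v_n})=|\det(v_1,\dots,v_n)|^s .
\]
For $Y\in X_k$ let $w_Y$ be a generator of $\bigwedge^kY$ of norm one. Let $\A^k$ consist of the integrals $\int_{X_k}\phi(Y)x_{w_Y}\,dY$ with $\phi$ real and locally constant. Then $\A=\bigoplus_k\A^k$ is a commutative graded algebra (\S\ref{product}). Let $\K\subset\A^1$ be the cone of strictly positive functions.

\begin{thm}\label{main}
Let $0\le k\le n/2$, let $\ell_0,\dots,\ell_{n-2k}\in\K$, and put $L=\ell_1\cdots\ell_{n-2k}$.
\begin{enumerate}
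\item (Poincar\'e duality) The pairing $\deg(\phi\psi)$ on $\A^k\times\A^{n-k}$ is non-degenerate.
\item (Hard Lefschetz) Multiplication by $L$ is a bijection $\A^k\to\A^{n-k}$.
\item (Hodge--Riemann) If $0\ne\phi\in\A^k$ and $\ell_0L\phi=0$, then $(-1)^k\deg(L\phi^2)>0$.
\end{enumerate}
If all the $\ell_i$ are $K$-invariant, the complexified kernel of $\ell_0L$ on $\A^k$ is the sum of the $\U_\la$ for which $\la$ has exactly $k$ parts.
\end{thm}

Every lattice $\La\subset V$ gives a class $\ell_\La=\int_\La x_v\,dv\in\K$, where $dv$ is the Haar probability measure. For $s=1$ the cosine transform identifies $\A$, formed on the dual space, with Alesker's algebra of non-Archimedean valuations \cite{Ale}. He proved (1), and he proved (2) when all the $\ell_i$ come from one lattice. He conjectured (2) and (3) for classes coming from several lattices. These conjectures are special cases of Theorem \ref{main}.

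The case $k=1$ is an Alexandrov--Fenchel inequality together with its equality case. Let $D(\La_1,\dots,\La_n)$ be the expectation of $|\det(v_1,\dots,v_n)|^s$, where the $v_i\in\La_i$ are independent and uniformly distributed.

\begin{cor}\label{AF}
For $n\ge2$,
\[
D(\La_1,\La_2,\La_3,\dots)^2\ge D(\La_1,\La_1,\La_3,\dots)\,D(\La_2,\La_2,\La_3,\dots),
\]
with equality if and only if $\La_1$ and $\La_2$ are homothetic.
\end{cor}

Theorem \ref{main} concerns measures of full support. At the opposite extreme are finite configurations of vectors, and for these the field can be discarded. A \emph{valuated matroid} $M$ of rank $n$ on a finite set $E$ \cite{DW} assigns a number $[B]\ge0$ to each $n$-subset $B\subset E$, not all zero, so that
\begin{equation}\label{exchange}
[S+e]\,[B]\le\max_{b\in B}\,[S+b]\,[B-b+e]
\end{equation}
whenever $|S|=n-1$, $|B|=n$ and $e\in E$. A bracket with a repeated element is zero. The sets with $[B]>0$ are the bases of a matroid. A spanning family of vectors in $V$ gives the example $[B]=|\det B|^s$, but in general no field is involved.

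Write $x_I=\prod_{e\in I}x_e$. Let $\B(M)$ be the quotient of $\R[x_e:e\in E]$ by the following relations:
\begin{itemize}
\item $x_e^2=0$, and $x_I=0$ if $I$ is dependent;
\item $[I'\cup J]\,x_I=[I\cup J]\,x_{I'}$ if $I,I'$ are independent sets spanning the same flat and $J$ completes them to bases.
\end{itemize}
In the example, $\B(M)$ is the algebra generated by the symbols $x_v$ of the given vectors. It usually fails Poincar\'e duality, but it embeds in a ring which has the whole package. The terms in the next statement are recalled in \S\ref{fans}.

\begin{thm}\label{fan}
Let $M$ be a valuated matroid with rational values, and let $\Sigma_M\subset\R^E$ be the set defined in \eqref{space}. Every rational simplicial fan with support $\Sigma_M$ which admits a strictly convex function is Lefschetz. In particular, its Chow ring satisfies Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations.

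If the fan refines the coordinate orthants, then the classes $x_e$ of the convex functions $\max(y_e,0)$ generate a copy of $\B(M)$, and $\deg x_B=[B]$.
\end{thm}

\begin{thm}\label{topheavy}
Let $M$ be a valuated matroid of rank $n$ with rational values, and let $\ell=\sum c_ex_e$ with all $c_e>0$. For $k\le n/2$, multiplication by $\ell^{n-2k}$ is injective from $\B^k(M)$ to $\B^{n-k}(M)$.
\end{thm}

\subsection{Related works}
Over $\R$, the Hodge--Riemann relations for even valuations were proved by Kotrbat\'y \cite{Kot} for the Euclidean ball. The mixed case is due to Bernig, Kotrbat\'y and Wannerer \cite{BKW}.

When $[B]\in\{0,1\}$, Theorem \ref{fan} is the K\"ahler package for the augmented Chow ring of a matroid \cite{B1}, a variant of the theorem of Adiprasito, Huh and Katz \cite{AHK}. In that case Theorem \ref{topheavy} is the result from which the Dowling--Wilson conjecture follows, proved in \cite{HW} for realizable matroids and in \cite{B2} in general. For valuated matroids, Br\"and\'en and Huh \cite{BH} proved that the polynomial $\sum_B[B]\prod_{e\in B}t_e$ is Lorentzian. This corresponds to the Hodge--Riemann relation in degree one, and it gives the inequality in Corollary \ref{AF} by approximation. The theorems above cover all degrees.

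Several tools are borrowed. The induction on dimension followed by a deformation is McMullen's \cite{McM}, in the form used in \cite{AHK}. The sets $X_N$ of \S\ref{cellular} underlie the cellular basis of Bader and Onn \cite{BO,Onn}. Lemma \ref{modification} is essentially due to Amini and Piquerez \cite{AP}, and the description of deletion as a modification goes back to Shaw \cite{Shaw}. The passage from Theorem \ref{fan} to Theorem \ref{topheavy} follows an idea of Amini, Huh and Larson \cite{AHL}.

There are two new ingredients. The first is that $|\det|^s$ has an expansion in the cellular basis whose signs depend only on the number of parts. The second is that a tropical linear space, written in multiplicative rather than logarithmic coordinates, is a cone which extends to a balanced fan.

\subsection{Organization of the paper and notations}
Section \ref{algebra} constructs $\A$, and Section \ref{hodge} proves Theorem \ref{main} and Corollary \ref{AF}. Section \ref{matroids} proves Theorems \ref{fan} and \ref{topheavy}. Section \ref{example} compares the places in degree one, and Section \ref{problems} lists some problems.

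{\em Notations:} $\OO$ is the ring of integers of $\F$, $\wp$ is its maximal ideal, and $Q=|\OO/\wp|$. A uniformizer has absolute value $Q^{-1}$. Exterior powers of $V$ carry the maximum norm. We have $K=\GL_n(\OO)$, and $K_j$ is the kernel of reduction modulo $\wp^j$, for $j\ge1$. The measure $dY$ is the $K$-invariant probability measure. A finite $\OO$-module $N\simeq\bigoplus\OO/\wp^{\la_i}$ has \emph{type} $\la$, and its \emph{rank} is the number of parts of $\la$. Finally $t^+=\max(t,0)$.

\section{The Grassmann algebra}\label{algebra}

\subsection{Space and product}\label{product}
Consider the continuous real functions $h$ on the cone of decomposable vectors in $\bigwedge^kV$ which satisfy $h(cw)=|c|^sh(w)$. Since $s>0$, restriction to the vectors $w_Y$ identifies them with all continuous functions on $X_k$. The dual space $\M^k$ is therefore the space of finite signed measures on $X_k$, and $x_w\in\M^k$ is evaluation at $w$. The formula
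\[
(\phi\psi)(h)=\iint h(w_Y\wedge w_{Y'})\,d\phi(Y)\,d\psi(Y')
\]
makes $\M=\bigoplus\M^k$ an associative algebra. It is commutative because $|-1|=1$, and $\GL_n(\F)$ acts on it by automorphisms.

The elements fixed by some $K_j$ are the measures with a locally constant density. They form the subalgebra $\A$. The invariants $\A_j=\A^{K_j}$ form a finite-dimensional subalgebra, and
\begin{equation}\label{dims}
\dim\A_j^k=\dim\A_j^{n-k},
\end{equation}
since these numbers count the free submodules of ranks $k$ and $n-k$ in $(\OO/\wp^j)^n$.

\begin{lem}\label{contraction}
Let $n\ge2$, let $\|v\|=1$, and put $\bar V=V/\F v$. The map $x_w\mapsto x_{\bar w}$ extends to an algebra homomorphism $\phi\mapsto\bar\phi$ from $\M(V)$ to $\M(\bar V)$. It maps $\A(V)$ into $\A(\bar V)$ and $\K(V)$ into $\K(\bar V)$. For $\phi\in\M^{n-1}(V)$ we have $\deg(x_v\phi)=\deg\bar\phi$.
\end{lem}

\begin{proof}
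Define $\bar\phi(h)$ as the value of $\phi$ on the function $w\mapsto h(\bar w)$. Multiplicativity and the degree formula hold for the symbols $x_w$, and they follow in general by integration. Each element of the $j$-th congruence subgroup of $\bar V$ lifts to an element of $K_j$ fixing $v$. Hence $\bar\phi$ is smooth if $\phi$ is. If $\phi\in\K(V)$, then $\bar\phi(h)>0$ for every nonzero $h\ge0$, so the locally constant density of $\bar\phi$ is strictly positive.
\end{proof}

\subsection{The cellular basis}\label{cellular}
For $Y\in X_k$ let $T(Y)\simeq(\F/\OO)^k$ be the image of $Y$ in $V/\OO^n$. For a finite submodule $N\subset V/\OO^n$ put
\[
X_N=\{Y\in X_k: N\subset T(Y)\}.
\]
This set is non-empty exactly when $\rk N\le k$. If $\wp^jN=0$, it is a union of $K_j$-orbits. The sets $X_N$ with $N\simeq(\OO/\wp^j)^k$ are precisely the $K_j$-orbits.

For $k\le n/2$, the cellular basis of the Hecke algebra of $X_k$ consists of the kernels
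\[
\mathtt c_\la(Y,Y')=\sum_{N\text{ of type }\la}\one_{X_N}(Y)\,\one_{X_N}(Y').
\]
The labels of the irreducibles are chosen so that the $\mathtt c_\mu$ with $\mu\subset\la$ span the same space as the projections onto the $\U_\mu$ with $\mu\subset\la$ \cite[\S2.2.2]{Onn}. The image of the operator $\mathtt c_\la$ is the span of the functions $\one_{X_N}$ with $N$ of type $\la$.

Let $\ell\in\K$ be the constant function $1$.

\begin{lem}\label{radon}
For $1\le k\le n/2$, the space $\ell\A^{k-1}$ is spanned by the functions $\one_{X_N}$ with $\rk N<k$. Its complexification is the sum of the $\U_\la$ with fewer than $k$ parts.
\end{lem}

\begin{proof}
Let $Y_0\in X_{k-1}$. The measure $\ell x_{w_{Y_0}}$ is positive, is supported on $\{Y\supset Y_0\}$, and is invariant under the stabilizer of $Y_0$ in $K$. Its mass does not depend on $Y_0$. Hence, up to a positive constant, $(\ell\phi)(Y)$ is the average of $\phi$ over the hyperplanes of $Y$.

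The space $\A^{k-1}$ is spanned by the indicator functions of the sets $\{Y_0:N\subset T(Y_0)\}$ with $\rk N<k$. The average of such a function over the hyperplanes of $Y$ is zero if $Y\notin X_N$. If $Y\in X_N$ it is positive. It then depends only on the type of $N$, because $\GL_k(\OO)$ is transitive on the submodules of a given type in $(\F/\OO)^k$. So multiplication by $\ell$ takes this function to a positive multiple of $\one_{X_N}$. The second assertion follows from the description of the labels.
\end{proof}

\begin{lem}\label{expansion}
For a finite $\OO$-module $N$ of rank $r$ put
\[
c(N)=|N|^{-s}\prod_{i=0}^{r-1}(1-Q^{s+i}),
\]
a nonzero number of sign $(-1)^r$. Then, boundedly on $X_k\times X_k$,
\[
\|w_Y\wedge w_{Y'}\|^s=\lim_{j\to\infty}\ \sum_{\wp^jN=0}c(N)\,\one_{X_N}(Y)\,\one_{X_N}(Y').
\]
\end{lem}

\begin{proof}
Suppose that $Y\cap Y'=0$. Then $\|w_Y\wedge w_{Y'}\|^{-1}$ is the index of $(Y\cap\OO^n)\oplus(Y'\cap\OO^n)$ in $(Y+Y')\cap\OO^n$. This index is the order of the kernel of $T(Y)\oplus T(Y')\to V/\OO^n$, which is $|T(Y)\cap T(Y')|$. If $Y\cap Y'\ne0$, the norm is zero and $T(Y)\cap T(Y')$ is infinite. In both cases $\|w_Y\wedge w_{Y'}\|^s=\lim_j|P_j|^{-s}$, where $P_j$ is the $\wp^j$-torsion of $T(Y)\cap T(Y')$.

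It remains to show that $|P|^{-s}=\sum_{N\subset P}c(N)$ for every finite module $P$. The M\"obius function $\mu(N',N)$ of the submodule lattice equals $(-1)^iQ^{i(i-1)/2}$ if $N/N'\simeq(\OO/\wp)^i$, and it vanishes if $N/N'$ is not killed by $\wp$. The $Q$-binomial theorem gives
\[
\sum_{N'\subset N}\mu(N',N)|N'|^{-s}
=|N|^{-s}\sum_{i=0}^r\genfrac[]{0pt}{}{r}{i}_Q(-1)^iQ^{i(i-1)/2}Q^{is}=c(N),
\]
and M\"obius inversion finishes the proof.
\end{proof}

\section{The Hodge--Riemann relations}\label{hodge}

\subsection{The strategy}
We first compute the signature for the $K$-invariant class $\ell$. We then show, by induction on $n$, that the forms never degenerate as the classes move in $\K$. At a fixed level $j$ all the spaces are finite-dimensional, so the signature cannot change.

Fix a level $j$, and write $a_k=\dim\A^k_j$ and $a_{-1}=0$. The \emph{signature} of a form is the number of positive eigenvalues minus the number of negative ones.

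\subsection{The invariant class}
For $k\le n/2$ put $H_k(\phi,\psi)=\deg(\ell^{n-2k}\phi\psi)$. Let $Z^k$ be the orthogonal complement of $\ell\A^{k-1}$ in $\A^k$ for the $L^2$ inner product.

\begin{prop}\label{spherical}
The decomposition $\A^k=Z^k\oplus\ell\A^{k-1}$ is $H_k$-orthogonal, and $(-1)^kH_k$ is positive definite on $Z^k$. The form $H_k$ is non-degenerate on $\A_j^k$, with signature
\begin{equation}\label{signature}
\sum_{i=0}^k(-1)^i(a_i-a_{i-1}).
\end{equation}
\end{prop}

\begin{proof}
On decomposable $2k$-vectors, the function $w\mapsto\deg(\ell^{n-2k}x_w)$ is $K$-invariant, homogeneous of degree $s$, and positive away from zero. It is therefore a positive multiple of $\|w\|^s$. Up to a positive constant,
\[
H_k(\phi,\psi)=\iint\|w_Y\wedge w_{Y'}\|^s\phi(Y)\psi(Y')\,dY\,dY'.
\]
The integral operator with this kernel commutes with $K$. The representation is multiplicity free, so the operator preserves the subrepresentation $\ell\A^{k-1}$. This gives the orthogonality.

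Let $\phi\in Z^k$. By Lemma \ref{radon}, $\int_{X_N}\phi=0$ whenever $\rk N<k$. Lemma \ref{expansion} now gives, up to the same constant,
\begin{equation}\label{squares}
(-1)^kH_k(\phi,\phi)=\sum_{\rk N=k}|c(N)|\Big(\int_{X_N}\phi\Big)^2 .
\end{equation}
The sets $X_N$ in this sum include the orbits of every congruence subgroup. Hence the sum is positive unless $\phi=0$.

Finally, $H_k(\ell\phi,\ell\psi)=H_{k-1}(\phi,\psi)$. By induction on $k$, multiplication by $\ell$ embeds $\A_j^{k-1}$ in $\A_j^k$ as a non-degenerate subspace. Its orthogonal complement $Z^k\cap\A_j$ has dimension $a_k-a_{k-1}$, and \eqref{signature} follows.
\end{proof}

By \eqref{dims} and the proposition, the pairing between $\A_j^k$ and $\A_j^{n-k}$ is perfect. This proves part (1) of Theorem \ref{main}. It also shows that the kernel of $\ell^{n-2k+1}$ on $\A^k$ is the $H_k$-orthogonal complement of $\ell\A^{k-1}$, which is $Z^k$. The last assertion of the theorem then follows from Lemma \ref{radon}.

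\subsection{Arbitrary positive classes}\label{mixed}

\begin{proof}[Proof of Theorem \ref{main}, parts (2) and (3)]
We use induction on $n$. The cases $n\le1$ are trivial. Take $j$ so large that $\A_j$ contains all the elements under consideration.

For (2) we may assume $k<n/2$, and by \eqref{dims} it suffices to prove injectivity. Write $L=\ell_1L'$ and suppose that $L\phi=0$. Let $\|v\|=1$. In $\bar V=V/\F v$ we have $\bar\ell_1\bar L'\bar\phi=0$, and $\bar L'$ has $(n-1)-2k$ factors. By Lemma \ref{contraction} and part (3) in dimension $n-1$,
\[
(-1)^k\deg(x_vL'\phi^2)=(-1)^k\deg(\bar L'\bar\phi^2)\ge0,
\]
with equality only if $\bar\phi=0$. The left side is a continuous function of the line $\F v$. Its integral against the strictly positive measure $\ell_1$ is $(-1)^k\deg(L\phi^2)=0$. Hence $\bar\phi=0$ for every $v$.

It follows that $\deg(x_v\ell^{n-2k-1}\phi\psi)=0$ for all $v$ and all $\psi\in\A^k$. Integrating over $v$ gives $H_k(\phi,\psi)=0$. So $\phi=0$ by Proposition \ref{spherical}.

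We turn to (3). By (1) and (2), the form $\deg(L\phi\psi)$ on $\A_j^k$ is non-degenerate for every choice of the factors of $L$ in $\K\cap\A_j$. This cone is convex and contains $\ell$, so the signature is always \eqref{signature}.

Apply the same remark in degree $k-1$ to $\ell_0^2L$. It shows that $\ell_0\A_j^{k-1}$ is a non-degenerate subspace of dimension $a_{k-1}$, whose signature is \eqref{signature} with its last term removed. The orthogonal complement therefore has dimension $a_k-a_{k-1}$ and signature $(-1)^k(a_k-a_{k-1})$. So it is definite, of sign $(-1)^k$. By Poincar\'e duality this complement is the kernel of $\ell_0L$ on $\A_j^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AF}]
We have $D(\La_1,\dots,\La_n)=\deg(\ell_{\La_1}\cdots\ell_{\La_n})$. Put $L=\ell_{\La_3}\cdots\ell_{\La_n}$, and choose $c$ so that $\phi=\ell_{\La_2}-c\,\ell_{\La_1}$ satisfies $\ell_{\La_1}L\phi=0$. The required inequality is $\deg(L\phi^2)\le0$. By Theorem \ref{main} it holds, with equality only for $\phi=0$.

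For a linear form $\xi$, the value of $\ell_\La$ on the function $|\xi|^s$ is a fixed constant times $\max_{v\in\La}|\xi(v)|^s$. Hence $\ell_{\La_1}$ and $\ell_{\La_2}$ are proportional exactly when the lattices are homothetic.
\end{proof}

\section{Valuated matroids}\label{matroids}

\subsection{Lefschetz fans}\label{fans}
All fans are rational and simplicial. We follow \cite{ADH}. The Chow ring $A(\Sigma)$ of a fan $\Sigma$ is the ring of real piecewise polynomial functions modulo the ideal generated by the linear functions. It is generated by the piecewise linear functions $z_r$, where $z_r$ is positive on the ray $r$ and zero on all other rays.

Suppose that $\Sigma$ has pure dimension $d$. A \emph{positive weight} assigns to each maximal cone $\sigma$ a nonzero $d$-vector $\omega_\sigma$ in its span, defined up to sign. Orient $\sigma$ by $\omega_\sigma$. The weight is \emph{balanced} if the chain $\sum\sigma\otimes\omega_\sigma$ has no boundary. Balanced weights with arbitrary real multiplicities form the dual space of $A^d(\Sigma)$. A positive one gives a degree map which is positive on $\prod_{r\subset\sigma}z_r$ for each maximal cone $\sigma$. The product of a weight with a piecewise linear function is its weighted corner locus.

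A piecewise linear function is \emph{strictly convex} if, for each cone $\sigma$ including $0$, it can be changed by a linear function so as to vanish on $\sigma$ and be positive on the other rays of the cones containing $\sigma$. The fan is \emph{Lefschetz} if the following hold.
\begin{itemize}
\item The balanced weights of dimension $d$ are the multiples of a positive one, and the degree pairing on $A(\Sigma)$ is perfect.
\item For strictly convex $\eta$ and $k\le d/2$, the map $\eta^{d-2k}:A^k\to A^{d-k}$ is bijective, and $(-1)^k\deg(\eta^{d-2k}\phi^2)$ is positive definite on the kernel of $\eta^{d-2k+1}$ in $A^k$.
\item The star of each nonzero cone $\sigma$ is Lefschetz of dimension $d-\dim\sigma$.
\end{itemize}

\begin{thm}[Ardila--Denham--Huh {\cite[Theorem 1.6]{ADH}}]\label{support}
Let two fans have the same support, and suppose that each admits a strictly convex function. If one of them is Lefschetz, so is the other.
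\end{thm}

\begin{lem}\label{modification}
Let $\Sigma'$ be a Lefschetz fan of dimension $d$ in a vector space $U$, admitting a strictly convex function. Let $f$ be a rational piecewise linear function on $\Sigma'$, and let $\Delta$ be a subfan which is either empty or Lefschetz of dimension $d-1$. Let $\rho$ be the ray through $(0,-1)\in U\times\R$. Let $\Sigma$ consist of the graphs $\tilde\sigma$ of $f$ over the cones $\sigma\in\Sigma'$, together with the cones $\tilde\tau+\rho$ for $\tau\in\Delta$.

If $\Sigma$ has a positive balanced weight, then it is Lefschetz and admits a strictly convex function.
\end{lem}

\begin{proof}
We use induction on $d$. Let $\pi$ be the projection to $U$ and let $t$ be the last coordinate.

The functions $z_r$ of $\Sigma'$ pull back to the corresponding functions of $\Sigma$. If $\Delta$ is non-empty, the remaining generator is $z_\rho=\pi^*f-t$. Hence $\pi^*:A(\Sigma')\to A(\Sigma)$ is onto. The functional $\deg_\Sigma\circ\,\pi^*$ is positive on the monomial of a maximal cone, so it is a positive multiple of $\deg_{\Sigma'}$. By Poincar\'e duality for $\Sigma'$, the map $\pi^*$ is also injective. This proves the first condition.

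The star of $\tilde\tau+\rho$ is the star of $\tau$ in $\Delta$. The star of $\tilde\sigma$ arises by the construction of the lemma from the stars of $\sigma$ in $\Sigma'$ and in $\Delta$, after subtracting from $f$ a linear function $m$ which agrees with it on $\sigma$. So the third condition holds by induction.

Let $\eta_0$ be strictly convex on $\Sigma'$. Then $\pi^*\eta_0$ is strictly convex on $\Sigma$. This is clear at the cones containing $\rho$. At $\tilde\sigma$, take the representative which works for $\sigma$ and add a small positive multiple of the linear function $m-t$. Thus the second condition holds for the class $\pi^*\eta_0$.

Now let $\eta$ be any strictly convex class. It is a combination of all the $z_r$ with positive coefficients, and it restricts to a strictly convex class on each star. Suppose that $\eta^{d-2k}\phi=0$ with $\phi\in A^k$ and $k<d/2$. As in \S\ref{mixed}, the Hodge--Riemann relations on the star of $r$ give $(-1)^k\deg(z_r\eta^{d-2k-1}\phi^2)\ge0$, with equality only if $z_r\phi=0$. A positive combination of these numbers vanishes. Hence $z_r\phi=0$ for all $r$, and $\phi=0$ by Poincar\'e duality. So hard Lefschetz holds on the whole convex cone of strictly convex classes. The signatures are then constant on this cone, and the Hodge--Riemann relations follow as in \S\ref{mixed}.
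\end{proof}

\subsection{Space and weight}
Let $M$ be a valuated matroid with rational values. For a basis $B$, $b\in B$ and $e\in E$, put $c^B_{eb}=[B-b+e]/[B]$. For $e\in B$ this is $\delta_{eb}$. Define
\begin{equation}\label{space}
\Sigma_B=\Big\{y\in\R^E:\ y_e=\max_{b\in B}c^B_{eb}\,y_b^+\ \text{ for all }e\notin B\Big\},\qquad
\Sigma_M=\bigcup_B\Sigma_B ,
\end{equation}
where an empty maximum is zero. Each \emph{apartment} $\Sigma_B$ is the graph of a piecewise linear map on $\R^B$. The logarithm of its positive part is a local tropical linear space in the sense of \cite{Rin}. On $\Sigma_B$ we have $y_e^+=\max_bc^B_{eb}y_b^+$ for every $e\in E$.

For two bases $B,B'$ and $i\in B'$, the axiom \eqref{exchange} with $S=B'-i$ reads
\begin{equation}\label{exchange2}
c^{B'}_{ei}\le\max_{b\in B}c^B_{eb}\,c^{B'}_{bi}.
\end{equation}

\begin{lem}\label{pivot}
\begin{enumerate}
\item If $y\in\Sigma_M$ and $B$ is any basis, then $y_e^+\le\max_{b\in B}c^B_{eb}y_b^+$ for all $e$.
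\item Let $y\in\Sigma_B$, $e\notin B$ and $b\in B$. If $c^B_{eb}>0$ and $y_e=c^B_{eb}y_b$, then $y\in\Sigma_{B-b+e}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $y\in\Sigma_{B'}$. Multiply \eqref{exchange2} by $y_i^+$ and take the maximum over $i\in B'$.

For (2), put $B'=B-b+e$ and fix $i\in B'$. We claim that $c^{B'}_{ai}y_i^+\le y_a^+$ for all $a\in B$. This is trivial for $a\ne b$. For $a=b$ we have $c^{B'}_{bi}=1/c^B_{eb}$ if $i=e$, and $c^{B'}_{bi}=c^B_{ei}/c^B_{eb}$ otherwise. In both cases $c^{B'}_{bi}y_i^+\le y_e/c^B_{eb}=y_b$, which proves the claim.

By \eqref{exchange2}, for every $g\in E$,
\[
c^{B'}_{gi}y_i^+\le\max_{a\in B}c^B_{ga}y_a^+=y_g^+ .
\]
Together with (1) this gives $y_g^+=\max_{i\in B'}c^{B'}_{gi}y_i^+$. Since $y_g\ge0$ for all $g\notin B'$, we obtain $y\in\Sigma_{B'}$.
\end{proof}

\begin{lem}\label{weight}
Every fan with support $\Sigma_M$ has a positive balanced weight $\omega^M$ with the following property. At a general point of $\Sigma_B$, the Pl\"ucker coordinate of $\omega^M$ indexed by $B$ is $\pm[B]$.
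\end{lem}

\begin{proof}
First take a fan in which every apartment is a subfan. For a maximal cone $\sigma\subset\Sigma_B$, let $\omega_\sigma$ be the $n$-vector in its span whose $B$-coordinate is $\pm[B]$. We claim that, for every $n$-set $B'$, the $B'$-coordinate of $\omega_\sigma$ is $\pm[B']$ if $B'$ is a basis with $\sigma\subset\Sigma_{B'}$, and is zero otherwise.

If $\sigma\subset\Sigma_{B'}$, the $B'$-coordinate is nonzero, because $\Sigma_{B'}$ projects injectively to $\R^{B'}$. Conversely, suppose that this coordinate is nonzero and $B'\ne B$. Pick $e\in B'\setminus B$. The function $y_e$ is not identically zero on the convex cone $\sigma$, so $y_e=c^B_{eb}y_b$ on $\sigma$ for a single $b\in B$ with $c^B_{eb}>0$. The coordinates indexed by $B'$ are independent on $\sigma$, so $b\notin B'$. By Lemma \ref{pivot}, $\sigma\subset\Sigma_{B-b+e}$. The corresponding coordinate of $\omega_\sigma$ is $\pm c^B_{eb}[B]=\pm[B-b+e]$. The claim follows by induction on $|B'\setminus B|$.

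In particular, $\omega_\sigma$ does not depend on $B$. By the claim, the $B$-coordinate of the chain $\sum\sigma\otimes\omega_\sigma$ is $[B]$ times the fundamental cycle of $\Sigma_B\simeq\R^B$, and it is zero if $B$ is not a basis. So the chain has no boundary.

For an arbitrary fan, pass to a refinement of the kind just considered. Balancing forces the weight to be constant inside each maximal cone of the original fan.
\end{proof}

\subsection{Deletion and contraction}
If $e$ is not a coloop, the deletion $M\setminus e$ keeps the brackets not containing $e$. If $e$ is not a loop, the contraction $M/e$ has the brackets $[S+e]$. Both are valuated matroids on $E-e$. Write $y=(y',t)$ with $t=y_e$.

\begin{lem}\label{deletion}
Let $e$ be neither a loop nor a coloop. Then $\Sigma_{M/e}\subset\Sigma_{M\setminus e}$, and there is a rational piecewise linear function $f$ on $\Sigma_{M\setminus e}$ such that
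\[
\Sigma_M=\operatorname{graph}(f)\ \cup\ \{(y',t):y'\in\Sigma_{M/e},\ t\le f(y')\}.
\]
\end{lem}

\begin{proof}
If $e\notin B$, then $\Sigma_B$ is the graph of a function on the corresponding apartment of $M\setminus e$. By Lemma \ref{pivot}(1), any two of these functions are bounded by each other where both are defined. So they glue to a function $f$.

Let $e\in B$, and let $\Delta_B$ be the apartment of $M/e$ attached to $B-e$. For $y'\in\Delta_B$ we have $(y',t)\in\Sigma_B$ exactly when
\[
t\le t_0=\min\{y_i/c^B_{ie}:\ i\notin B,\ c^B_{ie}>0\}.
\]
The set is non-empty because $e$ is not a coloop. By Lemma \ref{pivot}(2), $(y',t_0)$ lies in an apartment whose basis avoids $e$. Hence $y'\in\Sigma_{M\setminus e}$ and $t_0=f(y')$.

If $(y',t)\in\Sigma_B$ and $y'\notin\Delta_B$, then $y_i=c^B_{ie}t>0$ for some $i\notin B$. By the same lemma, this point lies on the graph of $f$.
\end{proof}

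\begin{proof}[Proof of Theorem \ref{fan}]
We prove the first assertion by induction on $|E|$. By Theorem \ref{support}, it suffices to find one Lefschetz fan with support $\Sigma_M$ which admits a strictly convex function.

If every element is a loop or a coloop, then $\Sigma_M$ is a coordinate subspace, and the fan of $(\mathbb P^1)^n$ will do. Otherwise choose $e$ as in Lemma \ref{deletion}. Take a complete fan in $\R^{E-e}$ with a strictly convex function, so fine that $\Sigma_{M\setminus e}$ and $\Sigma_{M/e}$ are supports of subfans and $f$ is linear on cones. Such a fan is obtained by stellar subdivisions of the fan of a rational hyperplane arrangement. The two subfans are Lefschetz by induction. Lemmas \ref{deletion}, \ref{weight} and \ref{modification} now give the required fan.

Suppose next that the fan refines the orthants. The class $x_e$ is also represented by $(-y_e)^+$. If $e$ is a loop, this function vanishes on $\Sigma_M$. If $e$ is not a loop, then by \eqref{space}
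\[
\Sigma_M\cap\{y_e<0\}=\Sigma_{M/e}\times\R_{<0},
\]
and $\omega^M$ is the product weight there. So the corner locus of $(-y_e)^+$ is $\Sigma_{M/e}\times\{0\}$, with the weight $\omega^{M/e}$.

Iterating, we find that $x_e^2\cdot\omega^M=0$, that $x_I\cdot\omega^M=0$ for dependent $I$, and that
\[
x_I\cdot\omega^M=\omega^{M/I}\qquad\text{for independent }I.
\]
In particular $\deg x_B=[B]$. By Poincar\'e duality, a class is determined by its product with $\omega^M$.

Let $I$ and $I'$ be independent sets spanning the same flat $G$. The coordinates indexed by $G$ vanish on both $\Sigma_{M/I}$ and $\Sigma_{M/I'}$. On $E\setminus G$ the two contractions are proportional \cite{DW}, with ratio $[I\cup J]/[I'\cup J]$. Hence the relations of $\B(M)$ hold in the Chow ring.

The space $\B^k(M)$ is spanned by one monomial $x_I$ for each flat $G$ of rank $k$. The support of $\omega^{M/I}$ has a maximal cone whose interior points have zero set exactly $G$. This cone does not lie in the support attached to any other flat of rank $k$. So these monomials have linearly independent images, and $\B(M)$ embeds.
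\end{proof}

\subsection{Hard Lefschetz for $\B(M)$}
The \emph{monodromy filtration} of a nilpotent operator $\ell$ is the increasing filtration $W$ for which $\ell W_a\subset W_{a-2}$ and $\ell^a:\Gr^W_a\to\Gr^W_{-a}$ is bijective for $a\ge0$. It satisfies $\ker\ell^{a+1}\subset W_a$.

We use the following theorem of Cattani and Kaplan \cite[Theorem 3.3]{CK}. An algebra as in the statement is a polarized mixed Hodge structure of Hodge--Tate type, and so defines a nilpotent orbit by \cite[\S4]{CKS}.

\begin{thm}\label{CK}
Let $A=\bigoplus_{k=0}^nA^k$ be a finite-dimensional commutative graded real algebra with Poincar\'e duality. Let $\eta,x_1,\dots,x_r\in A^1$, and suppose that every combination of them with positive coefficients satisfies hard Lefschetz and the Hodge--Riemann relations. Then the monodromy filtration $W$ of $\sum c_ix_i$ is the same for all $c_i>0$. For $j\ge0$ and every integer $k$, the map
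\[
\eta^j:\Gr^W_aA^k\longrightarrow\Gr^W_aA^{k+j},\qquad a=n-2k-j,
\]
is bijective.
\end{thm}

\begin{proof}[Proof of Theorem \ref{topheavy}]
Embed $\B(M)$ in a Chow ring $A$ as in Theorem \ref{fan}, and let $\eta$ be strictly convex. The functions $y_e^+$ are convex on $\R^E$, so every positive combination of $\eta$ and the $x_e$ is strictly convex. Hence Theorem \ref{CK} applies. Let $W$ be the monodromy filtration of $\ell$. It is also that of $\ell+x_e$, so
\begin{equation}\label{lower}
x_eW_a\subset W_{a-2}\qquad\text{for all }e\in E.
\end{equation}

Since $\ell^n\ne0$ and $\ell^{n+1}=0$, we have $\Gr^W_aA^0=0$ for $a\ne n$. We claim that
\begin{equation}\label{bound}
A^j\subset W_{n-j-1}\qquad\text{for }j\ge1.
\end{equation}
Indeed, let $a\ge n-j$ and put $i=a-n+2j\ge j$. By Theorem \ref{CK}, $\Gr^W_aA^j\simeq\Gr^W_aA^{j-i}$. The latter space is zero if $i>j$. It is also zero if $i=j$, because then $a=n-j<n$.

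The case $k=n/2$ is trivial, so let $k<n/2$. Suppose that $0\ne\phi\in\B^k(M)$ and $\ell^{n-2k}\phi=0$. Then $\phi\in W_{n-2k-1}$. So $\phi$ has nonzero image in $\Gr^W_a$ for some $a=n-2k-j$ with $j\ge1$. By Theorem \ref{CK}, $\eta^j\phi\notin W_{a-1}$.

On the other hand, $\phi$ is a homogeneous polynomial of degree $k$ in the $x_e$. By \eqref{bound} and \eqref{lower},
\[
\phi\,\eta^j\in W_{n-j-1-2k}=W_{a-1}.
\]
This is a contradiction.
\end{proof}

\section{Example}\label{example}

In degree one, the interpolation of \cite[\S4]{Onn} shows why the non-Archimedean places allow every $s>0$. For $k=1$, Lemma \ref{expansion} reads
\[
\|v\wedge v'\|^s=1-(Q^s-1)\sum_{j\ge1}Q^{-js}\,\one\big[\OO v\equiv\OO v'\bmod\wp^j\big]
\]
for vectors of norm one. Let $\varepsilon_\la$ be the eigenvalue of this kernel on $\U_\la$, divided by its eigenvalue on the constants. Summing a geometric series gives
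\begin{equation}\label{padic}
\varepsilon_\la=Q^{-\la(s+n-1)}\,\frac{(1-Q^s)(1-Q^{-1})}{(1-Q^{1-n})(1-Q^{-s-n})},\qquad\la\ge1 .
\end{equation}

In the quantum model, the point $q^j$ has mass proportional to $a^j(b;q)_j/(q;q)_j$. The spherical functions are the little $q$-Jacobi polynomials ${}_2\phi_1(q^{-\la},abq^{\la-1};a;q,qx)$. The kernel becomes the function $q^j\mapsto z^j$, with $0<z<1$. The $q$-binomial theorem and the $q$-Saalsch\"utz sum give
\[
\varepsilon_\la^q=(az)^\la\,\frac{(z^{-1};q)_\la\,(b;q)_\la}{(a;q)_\la\,(abz;q)_\la}.
\]
These numbers are non-positive for all $\la\ge1$ exactly when $q\le z$.
\begin{description}
\item[Archimedean] The real place is the limit $q\to1$ with $a=q^{(n-1)/2}$, $b=q^{1/2}$ and $z=q^{s/2}$. The condition becomes $s\le2$.
\item[Non-Archimedean] Put $q=0$, $a=Q^{1-n}$, $b=Q^{-1}$ and $z=Q^{-s}$. We recover \eqref{padic}, and the condition disappears.
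\end{description}

\section{Related problems}\label{problems}

\subsection{Irrational values}
Theorem \ref{main} holds for all real $s>0$, whereas Theorems \ref{fan} and \ref{topheavy} assume rational brackets. The set $\Sigma_M$ and its weight make sense for real brackets. Rationality enters only through the results quoted on fans, chiefly Theorem \ref{support}. We expect that it can be dropped.

\subsection{Degenerate classes}
Corollary \ref{AF} settles the case of equality for lattices, and its proof applies to all classes in $\K$. The case of equality for positive measures without full support is not treated here. Over $\R$ the corresponding problem is the description of the extremals of the Alexandrov--Fenchel inequality for zonoids.

\subsection{A quantum algebra}
The computation in Section \ref{example} interpolates the Hodge--Riemann form of the invariant class. It would be interesting to interpolate the algebra $\A$ and the cone $\K$ themselves, and so to obtain the mixed relations at all places from one statement.

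\end{document}
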